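\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{re}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ba}{\mathbf{a}}

\begin{document}

\title[Inelastic collisions in the $b$-family]{Elastic collisions characterize the Camassa-Holm and Degasperis-Procesi equations in the $b$-family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $b$-family of shallow water models contains the Camassa-Holm ($b=2$) and Degasperis-Procesi ($b=3$) equations, whose smooth solitons collide elastically. We prove that no other member with $b>1$ has this property. For every such $b$, every speed of the faster wave and all but finitely many speeds of the slower one, the solution formed by two incoming solitary waves eventually stays at a positive distance from all sums of two separated solitary waves. The amplitudes are arbitrary. One difficulty is that the profiles are not explicit and there is no small parameter. Another is that the trace of the collision can be exponentially smaller than the tails of the waves themselves. We detect this trace as a pole of a Laplace transform, and we compute the leading term of the corresponding reflection coefficient, whose sign is governed by $(b-2)(b-3)$.
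\end{abstract}

\maketitle

\section{Introduction}

Solitary waves entered mathematics through the observations of Russell \cite{Rus} and the equation of Korteweg and de Vries (KdV) \cite{KdV}. They became solitons when Zabusky and Kruskal \cite{ZK} saw, in their computations, such waves emerge from an encounter with their shapes and speeds intact. The inverse scattering method \cite{GGKM} accounted for this by exact $N$-soliton solutions. Elastic collisions have since been regarded as a signature of integrability, a view supported by experiments such as those of \cite{BPS} on the non-integrable Benjamin-Bona-Mahony (BBM) equation.

The dynamics long before and long after a collision can be studied without integrability. Martel, Merle and Tsai \cite{MMT} proved the stability of well-ordered trains, and Martel \cite{Mar} proved the existence and uniqueness of asymptotic multi-solitons. Much less is known about the collision itself. For the quartic KdV equation, Martel and Merle proved inelasticity when one wave is much smaller than the other \cite{MM1}, when the two are nearly equal \cite{MM2}, and for speed ratios in $(3/4,1)$ \cite{MM3}. Their conjecture for all ratios is the subject of the recent preprint \cite{LY}. The first two regimes were treated for the BBM equation in \cite{MMM,MM4}. Mu\~noz \cite{Mu} characterized the integrable generalized KdV equations by the collisions of small waves of very different sizes. These works concern semilinear equations, and they treat either an asymptotic regime or one equation with explicit solitary waves.

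In this paper, we study collisions for the quasilinear $b$-family
\begin{equation}\label{bCH}
m_t+2\kappa u_x+b\,mu_x+um_x=0,\qquad m\triangleq u-u_{xx},\qquad b>1,\quad \kappa>0,
\end{equation}
in the space $\mathcal X\triangleq\{u\in H^3(\R): m+2\kappa/b>0\}$. The cases $b=2$ and $b=3$ are the Camassa-Holm (CH) equation \cite{CH} and the Degasperis-Procesi (DP) equation \cite{DP,DHH}. The other members approximate shallow water waves to the same order \cite{DGH}, but they fail the algebraic tests of integrability \cite{DP,MN}.

For the CH and DP equations, explicit smooth $N$-solitons are given in \cite{Mat0,Mat1,Mat2}. Li, Liu and Wu \cite{LLW} proved that trains of DP solitons are orbitally stable; see \cite{CLLW} for the asymptotic stability of CH trains and \cite{DJL} for linear asymptotic stability in the DP case. For general $b>1$, a single wave is orbitally stable \cite{LP,LL}. The nature of collisions in the non-integrable models of this type is noted as unknown in \cite{NO} and is studied by weak asymptotics in \cite{Om}. We are not aware of an earlier proof that a collision of smooth solitary waves of \eqref{bCH} is inelastic.

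We begin with the waves themselves.

\begin{prop}[existence \cite{LP}]
For each $c>2\kappa$, equation \eqref{bCH} has a unique solitary wave $\phi_c(x-ct)$ with an even, smooth, positive profile $\phi_c\in\mathcal X$. The profile decays at the exponential rate $\mu=\sqrt{1-2\kappa/c}$.
\end{prop}

Let $2\kappa<c_1<c_2$. A solution $u\in C(\R;\mathcal X)$ is an \emph{incoming two-soliton} if there are $x_1(t),x_2(t)$ such that
\begin{equation}\label{pure}
\big\Vert u(t)-\phi_{c_1}(\cdot-x_1(t))-\phi_{c_2}(\cdot-x_2(t))\big\Vert_{H^3}\to0
\end{equation}
and $x_1-x_2\to+\infty$ as $t\to-\infty$. The collision is \emph{elastic} if \eqref{pure} also holds as $t\to+\infty$, with $x_2-x_1\to+\infty$. The main result is the following.

\begin{theorem}[Inelasticity of collisions]\label{main}
Let $b>1$ and $\kappa>0$.
\begin{enumerate}
\item For all $2\kappa<c_1<c_2$ there is an incoming two-soliton $u$. It is unique up to translations in $t$ and $x$.
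\item Suppose that $b\notin\{2,3\}$. For every $c_2>2\kappa$ there is a finite set $\mathcal E\subset(2\kappa,c_2)$ with the following property. If $c_1\in(2\kappa,c_2)\setminus\mathcal E$, there are $\alpha>0$ and $T\in\R$ such that
\begin{equation}\label{defect}
\big\Vert u(t)-\phi_{c_1'}(\cdot-x_1)-\phi_{c_2'}(\cdot-x_2)\big\Vert_{H^3}\geq\alpha
\end{equation}
for all $t\geq T$, all $c_1',c_2'>2\kappa$ and all $x_1,x_2$ with $|x_2-x_1|\geq1/\alpha$.
\end{enumerate}
\end{theorem}

Together with the explicit two-solitons of \cite{Mat0,Mat1}, this gives a dynamical counterpart of the algebraic classification.

\begin{coro}
For $b>1$ the following are equivalent: {\rm(a)} $b\in\{2,3\}$; {\rm(b)} every collision of two solitary waves is elastic; {\rm(c)} some solitary wave collides elastically with slower waves of infinitely many speeds.
\end{coro}

\begin{re}
As $\mathcal E$ is finite, the theorem covers, for every $c_2$, both the regime of a small second wave and that of nearly equal waves.
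\end{re}

\begin{re}
The set $\mathcal E$ is the zero set of the reflection coefficient \eqref{refl}. We expect it to be empty, but we have not proved this. The constant $\alpha$ is not made explicit.
\end{re}

The proof has three main steps. First, in mass coordinates the equation becomes a semilinear system, and the methods of \cite{MMT,Mar,LLW} show that a solution which approaches a train does so exponentially fast. Second, the tail of the slow wave is partly reflected by the fast wave before they meet, and we show that an elastic collision leaves no room for the reflected part. The idea of contradicting purity through a spatial tail is due to Martel and Merle \cite{MM3}. Here the reflected part may decay faster than the tail of the slow wave, and we isolate it by analytic continuation of a Laplace transform. Third, the reflection coefficient is analytic in $c_1$ up to both endpoints. Its leading term is a multiple of $\partial_c(M/\mu)$, where $M$ is a mass of the fast wave, and this derivative has the sign of $(b-2)(b-3)$.

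Section 2 sets up the system and the estimates for one wave. Section 3 derives Theorem \ref{main} from a series of lemmas, which are proved in Section 4.

\bigskip
\noindent{\bf Notations.} We write $\Vert\cdot\Vert$ for the norm of $H^1(\R)$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ product. The positive constants $C,\gamma,\delta$ may change from line to line. The first component of a vector $\zeta$ is $\zeta^1$. We put $a\triangleq b-1$ and $c(\nu)\triangleq b/(1-\nu^2)$.

\section{Well-posedness and \emph{a priori} estimates}

\subsection{Well-posedness}
After rescaling $t$ and $u$, we may assume that $2\kappa=b$. Set
\[
w\triangleq-\tfrac1b\log(1+m),\quad s\triangleq e^w,\quad r\triangleq e^{-aw},\quad p\triangleq u_x,\quad G\triangleq s-1+\frac{r-1}{a}.
\]
Equation \eqref{bCH} reads $(1/s)_t+(u/s)_x=0$, so there is a coordinate $y$ with $dx=s\,dy+u\,dt$. This is the reciprocal transformation of \cite{DHH}. In the variables $(t,y)$,
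\begin{equation}\label{sys}
w_t=p,\qquad p_y=s(1+u)-r,\qquad u_y=sp.
\end{equation}
We write this as $\cD Z=\cN(Z)$, where $Z=(w,p,u)$ and $\cD=\mathrm{diag}(\partial_t,\partial_y,\partial_y)$. Let $A(Z)\triangleq\cN'(Z)$ and $A_0\triangleq A(0)$. The system is invariant under translations and under the reflection
\begin{equation}\label{PT}
(w,p,u)(t,y)\mapsto(w,-p,u)(-t,-y).
\end{equation}

\begin{prop}[Global existence]
System \eqref{sys} defines a smooth global flow for $w\in H^1$, which conserves
\[
P(w)\triangleq\int\mathfrak p\,dy,\quad \mathfrak p\triangleq\tfrac12\big(w_y^2+(s-1)^2\big),\qquad E(w)\triangleq\int G\,dy.
\]
\end{prop}

\begin{proof}
The last two equations are
\begin{equation}\label{ell}
(p\pm u)_y=\pm s\,(p\pm u)+s-r.
\end{equation}
They determine $p,u\in H^1$ as smooth functions of $w\in H^1$. Thus \eqref{sys} is an ordinary differential equation in $H^1$, whose vector field is bounded on bounded sets. Direct computation gives
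\begin{equation}\label{laws}
\mathfrak p_t=\big(u(s-1)+G\big)_y,\qquad G_t=\tfrac12(p^2-u^2)_y.
\end{equation}
Finally, $\sup(e^w-1-w)\leq\int|s-1||w_y|\leq P$. So $P$ bounds $w$ in $L^\infty$, and then in $H^1$.
\end{proof}

These are combinations of the conservation laws used in \cite{LP}. Conversely, a solution of \eqref{sys} determines $x(t,y)$ up to a constant, and hence a solution of \eqref{bCH} in $\mathcal X$.

Since $s$ and $1/s$ are bounded, the $H^1$ norms of $w$ and $m$ on corresponding intervals are comparable. On bounded intervals the change of variables is continuous in $H^1$ in both directions. Hence a sequence $u_n$ approaches in $H^3$ a sum of two given solitary waves, at a distance tending to infinity, if and only if $w_n$ does so in $H^1$. From now on we work with \eqref{sys}.

\subsection{\emph{A priori} estimates}
The free system $\cD\zeta=A_0\zeta$ has the solutions $\zeta^1=e^{\nu(y-c(\nu)t)}$. Given a speed $c$, put
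\[
\lambda(\nu)\triangleq\nu\big(c-c(\nu)\big),\qquad \Vert f\Vert_\nu\triangleq\Vert e^{-\nu(y-ct)}f\Vert_{L^2}.
\]

\begin{prop}[Weighted backward estimate]\label{back}
Let $0\leq\nu\leq\bar\nu<1$. Let $\zeta,F$ be continuous in $t$ with values in $L^2$, with $\Vert F\Vert_\nu$ locally bounded, and suppose that
\[
\cD\zeta=(A_0+B)\zeta+F,\qquad |B(t,y)|\leq\eta.
\]
If $\eta$ is small, depending on $b$ and $\bar\nu$, then for $t\leq t_1$ and $\omega=\lambda(\nu)-C\eta$,
\[
\Vert\zeta(t)\Vert_\nu\leq Ce^{\omega(t-t_1)}\Vert\zeta^1(t_1)\Vert_\nu+C\Vert F(t)\Vert_\nu+C\int_t^{t_1}e^{\omega(t-t')}\Vert F(t')\Vert_\nu\,dt'.
\]
If $\Vert\zeta\Vert_0+\Vert F\Vert_0=O(e^{-\delta t})$ as $t\to+\infty$ with $\delta>C\eta$, one may take $t_1=+\infty$ and omit the first term.
\end{prop}

\begin{proof}
The operator $(1-\partial_y^2)^{-1}$ and its derivative are bounded for $\Vert\cdot\Vert_0$ and $\Vert\cdot\Vert_\nu$. We solve the last two equations by a Neumann series and obtain
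\[
\zeta^1_t=K_0\zeta^1+K_1(t)\zeta^1+K_2(t)F,\qquad K_0=-b\partial_y(1-\partial_y^2)^{-1},
\]
where $K_1=O(\eta)$ and $K_2=O(1)$ in both norms. For $\mathrm{Re}\,\nu'=\nu$,
\[
\mathrm{Re}\,\frac{\nu'}{1-\nu'^2}=\frac{\nu(1-|\nu'|^2)}{|1-\nu'^2|^2}\leq\frac{\nu}{1-\nu^2}.
\]
By Plancherel's theorem, the free evolution from $t'$ back to $t$ has norm at most $e^{\lambda(\nu)(t-t')}$ for $\Vert\cdot\Vert_\nu$. We solve the Duhamel equation in the intersection of the two spaces and use uniqueness in $L^2$. Gronwall's lemma gives the estimate. Under the last hypothesis, the contribution of $\zeta^1(t_1)$ tends to zero in $L^2$ as $t_1\to\infty$.
\end{proof}

\subsection{Positivity of quadratic form}
Let $c>b$ and $\xi\triangleq b/c=1-\mu^2$. The wave $\phi_c$ corresponds to the solution $Z_c(y-ct)$ with $Z_c=(Q,-cQ',c(1-e^Q))$. Here $Q=Q_c$ is the even negative solution of
\begin{equation}\label{prof}
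Q''=s(s-1)+\frac{r-s}{c},\qquad Q'^2=(1-s)^2-\frac{2G}{c},
\end{equation}
with $s,r,G$ evaluated at $w=Q$. Near $-\infty$ this is a scalar analytic equation $Q'=\mu Q+O(Q^2)$, which can be linearized analytically. So $Z_c(z)=\cZ_c(e^{\mu z})$, where $\cZ_c$ is smooth on $[0,\infty)$ and analytic near $0$. In particular $Q\sim\varrho e^{\mu z}$ at $-\infty$, with $\varrho<0$.

We write $P,E$ also for $P(Q_c),E(Q_c)$, and define $M\triangleq\xi\int(G+1-s)\,dz$. Equations \eqref{prof} imply $Q''-\frac12Q'^2-\frac12(s^2-1)=\xi(G+1-s)$. Moreover, $Q$ is a critical point of $\cF_c\triangleq P-E/c$. Consequently,
\begin{equation}\label{rel}
\int(s-1)\,dz=-M-P,\qquad (c-b)M=b(E+P),\qquad \partial_cE=c\,\partial_cP.
\end{equation}

\begin{lemma}\label{mono}
For all $c>b$, the derivative $\partial_c(M/\mu)$ has the sign of $(b-2)(b-3)$, and $\partial_cP>0$. Also, $P,E\to0$ as $c\downarrow b$, and $\phi_c(0)\to\infty$ as $c\to\infty$.
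\end{lemma}

\begin{proof}
Let $q=1-s\in(0,1)$ and
\[
R(q)\triangleq\frac{2G}{bq^2}=\sum_{n\geq0}R_nq^n,\qquad R_n=\frac{2(b+1)\cdots(b+n)}{(n+2)!}.
\]
The function $\tau=Q'/q$ satisfies $\tau^2=1-\xi R$ and $\tau'=\frac12\xi qsR_q>0$. So $\vartheta=\tau/\mu\in(-1,1)$ can serve as the variable of integration. Since $R(q)=(1-\mu^2\vartheta^2)/(1-\mu^2)$, we have $\partial_cq>0$ at fixed $\vartheta$. The change of variable gives
\[
\frac M\mu=\int_{-1}^1\Theta(q)\,d\vartheta,\qquad E=b\mu\int_{-1}^1\frac{R(q)\,\Xi(q)}{1-\mu^2\vartheta^2}\,d\vartheta,
\]
where $\Theta\triangleq(2+bqR)/(sR_q)$ and $\Xi\triangleq qR/(sR_q)$. These formulas, \eqref{rel} and $\phi_c(0)=cq(0)$ give the stated limits.

Now $sR_q=\sum d_nq^n$ and $2+bqR=\sum\theta_nd_nq^n$, where
\[
d_n=\frac{an+a+2}{n+3}R_n,\qquad \theta_n=\frac{b(n+2)(n+3)}{(n+b)(an+a+2)}=\frac ba\cdot\frac{x_n+3}{x_n+a+2/a},
\]
and $x_n=n+1+\frac2{n+1}$. We have $x_0=x_1<x_2<\cdots$ and
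\[
a+\frac2a-3=\frac{(b-2)(b-3)}a.
\]
By the classical identity for quotients of power series \cite{BK},
\[
q(sR_q)^2\,\Theta_q=\sum_{i<n}(n-i)(\theta_n-\theta_i)d_nd_iq^{n+i}.
\]
Hence $\Theta_q$ has the sign of $(b-2)(b-3)$, which proves the first claim.

The inequality $\partial_cP>0$ is the stability criterion of \cite{LP,LL}; we include a short proof. It suffices to show that $R\,\Xi$ increases with $q$. If $a\leq1$, the coefficient ratios $0,\theta_1/b,\theta_2/b,\dots$ of $\Xi$ are nondecreasing, so $\Xi$ increases.

If $a\geq1$, put $v=qsR_q/R$ and $h=(a+2)q$, so that $R\,\Xi=q^2R/v$. Since $d_n\geq\frac{a+2}3R_n$, we have $v\geq h/3$. The identity $aG+G_w=-bq$ gives $v=h-2+2/R$. Therefore $v+2/R\geq\max\{h/3,\,2-h/3\}\geq1>s$, and
\[
qsv\,\partial_q\log(R\,\Xi)=v\,(2s+v+2/R)-sh>3sv-sh\geq0.\qedhere
\]
\end{proof}

The Hessian of $\cF_c$ at $Q$ is
\[
\cL\triangleq-\partial_z^2+U,\qquad U\triangleq2s^2-s-\frac{s+ar}{c}.
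\]
By Sturm's theorem it has one simple negative eigenvalue, its kernel is spanned by $Q'$, and the rest of its spectrum is positive and bounded away from zero. Furthermore,
\begin{equation}\label{dc}
\cL\,\partial_cQ=\frac{r-s}{c^2}=-\frac1cP'(Q),\qquad \langle\cL\,\partial_cQ,\partial_cQ\rangle=-\frac1c\,\partial_cP<0.
\end{equation}
As in \cite[Section 3]{GSS}, these facts imply that $\cL$ is coercive on the orthogonal complement of $P'(Q)$ and $Q'$. Equivalently,
\begin{equation}\label{coer}
\gamma\Vert f\Vert^2\leq\langle\cL f,f\rangle+C\langle P'(Q),f\rangle^2+C\langle Q',f\rangle^2,\qquad f\in H^1.
\end{equation}

\section{Decomposition and properties of solutions near two solitary waves}

Fix $b<c_1<c_2$. Let $Q_j=Q_{c_j}$ and $Z_j(t,y)=Z_{c_j}(y-c_jt)$. Unless stated otherwise, the quantities $c,\mu,Q,\cL,\lambda(\cdot),\Vert\cdot\Vert_\nu$ refer to the fast wave, and $z\triangleq y-c_2t$. Let $k\in(0,\mu)$ be the decay rate of the slow wave. Then $c_1=c(k)$ and
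\[
\lambda_1\triangleq\lambda(k)=k(c_2-c_1).
\]

For $\sigma>0$, the equation $\lambda(\nu)=\sigma$ is the cubic
\begin{equation}\label{cubic}
c\nu^3-\sigma\nu^2-(c-b)\nu+\sigma=0.
\end{equation}
One root lies in $(-1,-\mu)$, as one sees by evaluating at the endpoints. The other two have positive sum and product, and thus positive real parts. The function $\lambda$ is strictly concave on $[0,\mu]$ and vanishes at both ends. So for $\sigma\leq\max_{[0,\mu]}\lambda$ these two roots lie in $(0,\mu)$.

For $\sigma=\lambda_1$ they are $k$ and a second root $k'$, possibly equal to $k$. The number $k'$ is the larger of the two distinct real roots of
\[
(1-k^2)\nu^2+k(1-\mu^2)\nu+k^2-\mu^2=0.
\]
It is analytic in $k\in[0,\mu]$, and it equals $\mu$ at $k=0$. With $\Lambda=\lambda_1/c$, Vieta's formulas give
\begin{equation}\label{vieta}
\Lambda(1+kk')=kk'(k+k').
\end{equation}

Let $e^{\sigma t}(f,\pi,\upsilon)(z)$ solve the linearization of \eqref{sys} at $Z_2$. Put $H=(\upsilon+csf)/\sigma$ and $\Lambda=\sigma/c$. Then $Y=(f,H)$ solves the third-order system
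\begin{equation}\label{ode}
\cL f+\Lambda f'=\Lambda sH,\qquad H'=sf.
\end{equation}
Since $s$ and $U$ are even, for two solutions with the same $\Lambda$ the expression
\[
\{Y,\tilde Y\}\triangleq\Lambda\big(f(z)\tilde f(-z)+H(z)\tilde H(-z)\big)-f'(z)\tilde f(-z)-f(z)\tilde f'(-z)
\]
is independent of $z$, and it is symmetric.

For $\nu\in(0,\mu]$ and $\Lambda=\lambda(\nu)/c$, let $Y_\nu$ be the Frobenius solution of \eqref{ode}, given for large negative $z$ by a convergent series
\begin{equation}\label{frob}
Y_\nu=e^{\nu z}\Big((\nu,1)+\sum_{n\geq1}\mathbf y_ne^{n\mu z}\Big).
\end{equation}
It exists because no root of \eqref{cubic} exceeds $\mu$. We define the \emph{reflection coefficient}
\begin{equation}\label{refl}
\cR(k)\triangleq\{Y_{k'},Y_k\}.
\end{equation}
We also set
\[
\cU(\alpha,L)\triangleq\Big\{w\in H^1:\ \Vert w-Q_1(\cdot-y_1)-Q_2(\cdot-y_2)\Vert\leq\alpha\ \text{ for some }y_2-y_1\geq L\Big\}.
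\]
Let $\cC_\sigma$ be the space of continuous maps $\zeta:(-\infty,T]\to H^1$ with the norm $\sup e^{-\sigma t}\Vert\zeta(t)\Vert$. The heart of the proof is the following statement, which is valid for every $b>1$.

\begin{prop}\label{key}
Let $Z$ solve \eqref{sys}, and suppose that
\begin{gather}
Z-Z_1-Z_2\in\cC_\delta\quad\text{for some }\delta>0,\label{in}\\
w(t_n)\in\cU(1/n,n)\quad\text{for some sequence }t_n\to+\infty.\label{out}
\end{gather}
Then $\cR(k)=0$.
\end{prop}

The proposition and the theorem rest on six lemmas.

\begin{lemma}[Stability of the outgoing train]\label{stab}
If $w(t_0)\in\cU(\alpha,L)$ with $\alpha$ small and $L$ large, then $w(t)\in\cU\big(C(\alpha+e^{-\delta L}),L/2\big)$ for all $t\geq t_0$. If \eqref{out} holds, there are $y_1^+,y_2^+$ such that, with $Z_j^+\triangleq Z_j(t,y-y_j^+)$,
\[
\Vert Z(t)-Z_1^+(t)-Z_2^+(t)\Vert\leq Ce^{-\delta t}\qquad\text{for large }t.
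\]
\end{lemma}

\begin{lemma}[Linear problem]\label{lin}
Let $\sigma>0$. The operator $\cD-A(Z_j)$ has a bounded inverse on $\cC_\sigma$. So does $\cD-\tilde A$ for $T$ sufficiently negative, provided that $\Vert\tilde A-A(Z_1+Z_2)\Vert\to0$ as $t\to-\infty$. The bounds are uniform as $T\to-\infty$. In particular, if $\zeta\in\cC_\delta$ for some $\delta>0$ and $(\cD-\tilde A)\zeta\in\cC_\sigma$, then $\zeta\in\cC_\sigma$.
\end{lemma}

For $t<0$, put $\ell\triangleq(c_2-c_1)|t|$ and $X\triangleq e^{\lambda_1t}=e^{-k\ell}$. The slow wave is centered at $z=\ell$, and far to its left
\[
Z_1=\cZ_{c_1}(Xe^{kz})=\sum_{n\geq1}\ba_nX^ne^{nkz},\qquad \ba_1\neq0.
\]
Let $N\geq1$ be the largest integer with $Nk<\mu$.

\begin{lemma}[Expansion before the collision]\label{exp}
Assume \eqref{in}. There are smooth functions $\varphi_1,\dots,\varphi_N$ of $z$, decaying exponentially at $-\infty$, such that for every $\beta\in(Nk,\mu)$,
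\begin{gather*}
|\varphi_n|+|\varphi_n'|\leq Ce^{(nk-\beta)z}\quad(z\geq0),\\
\Big\Vert Z-Z_1-Z_2-\sum_{n=1}^NX^n\varphi_n\Big\Vert\leq Ce^{-\beta\ell}\quad(t\to-\infty).
\end{gather*}
With $\Phi_0\triangleq Z_c$ and $\Phi_n\triangleq\ba_ne^{nkz}+\varphi_n$, the sum $\sum_{n=0}^NX^n\Phi_n$ solves \eqref{sys} up to terms of order $X^{N+1}$.
\end{lemma}

\begin{lemma}[Tail after the collision]\label{tail}
Assume \eqref{out}. Then $\Vert Z(t)-Z_1^+(t)\Vert_\nu<\infty$ for every $t\in\R$ and every $\nu\in[0,\mu)$.
\end{lemma}

\begin{lemma}[Absence of the reflected wave]\label{absent}
Assume \eqref{in} and \eqref{out}, and let $\theta\triangleq e^{-ky_1^+}$. Then for some $\nu>k'$,
\[
\Phi_1=\theta\,\ba_1e^{kz}+O(e^{\nu z})\qquad\text{as }z\to-\infty.
\]
\end{lemma}

\begin{lemma}[Reflection coefficient]\label{coef}
The function $\cR$ extends analytically to $[0,\mu]$. As $k\to0$,
\[
\varrho\,\cR(k)=\frac{2c\mu}{3-\mu^2}\,\partial_c\Big(\frac M\mu\Big)\Lambda^2+O(\Lambda^3),\qquad \Lambda=\frac{\lambda(k)}c.
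\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{exp}, $e^{\lambda_1t}\Phi_1$ solves the linearization at $Z_2$. Let $Y$ be the corresponding solution of \eqref{ode}. After multiplication by a nonzero constant,
\[
Y=e^{kz}\big((k,1)+O(e^{-\beta z})\big)\qquad\text{as }z\to+\infty,
\]
where $k<\beta<\mu$, and this expansion may be differentiated. Hence
\[
\{Y,Y_{k'}\}=e^{(k-k')z}\big(\Lambda(1+kk')-kk'(k+k')+O(e^{-\beta z})\big).
\]
Using \eqref{vieta} and letting $z\to+\infty$, we find $\{Y,Y_{k'}\}=0$.

By Lemma \ref{absent}, $Y-\theta Y_k=o(e^{k'z})$ at $-\infty$. If $k\leq k'$, the only solution of \eqref{ode} with such decay is zero. If $k>k'$, the only ones are the multiples of $Y_k$. In both cases $Y$ is a nonzero multiple of $Y_k$, so $\cR(k)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) The function $Z=Z_1+Z_2+\zeta$ solves \eqref{sys} when
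\[
\big(\cD-A(Z_1+Z_2)\big)\zeta=\cN(Z_1+Z_2)-\cN(Z_1)-\cN(Z_2)+O(\zeta^2).
\]
The source belongs to $\cC_\delta$ for small $\delta$. Lemma \ref{lin} and the contraction principle give a solution satisfying \eqref{in}, and it extends globally.

Conversely, by \eqref{PT} and Lemma \ref{stab}, any incoming two-soliton converges exponentially at $-\infty$ to translates of $Z_1$ and $Z_2$. Since $c_1\neq c_2$, a translation in $(t,y)$ reduces this to \eqref{in}. The difference $\zeta\in\cC_\delta$ of two such solutions satisfies $(\cD-\tilde A)\zeta=0$, where $\tilde A$ is the mean of $A$ over the segment joining them. It vanishes by Lemma \ref{lin}.

(2) Let $\mathcal E=\{c(k):0<k<\mu,\ \cR(k)=0\}$. By Lemmas \ref{mono} and \ref{coef}, $\cR$ is analytic on the closed interval $[0,\mu]$ and does not vanish identically. Thus $\mathcal E$ is finite.

Suppose that $c_1\notin\mathcal E$ and that \eqref{defect} fails for all $\alpha$ and $T$. Then, along a sequence $t_n\to+\infty$, the solution approaches sums of two solitary waves whose distance tends to infinity. Their speeds are bounded, because $u$ is bounded and the profiles are positive. Passing to a subsequence, they converge to $c_1',c_2'\in[b,\infty)$, where the speed $b$ stands for the zero wave. By conservation,
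\[
\sum_jP(Q_{c_j'})=\sum_jP(Q_{c_j}),\qquad \sum_jE(Q_{c_j'})=\sum_jE(Q_{c_j}).
\]
Along the family of waves $P$ increases and $dE/dP=c$, so $E$ is a strictly convex function of $P$. It follows that $\{c_1',c_2'\}=\{c_1,c_2\}$.

Suppose that the fast wave is on the left for infinitely many $n$. Applied to the reflected solution from time $-t_n$ to time $0$, Lemma \ref{stab} places $w(0,-\cdot)$ in $\cU(\alpha,L)$ for every $\alpha,L>0$. This is impossible for a fixed $H^1$ function. Therefore \eqref{out} holds along a subsequence. Proposition \ref{key} then gives $\cR(k)=0$, a contradiction.
\end{proof}

\section{Proof of Lemmas}

\begin{proof}[Proof of Lemma \ref{stab}]
While $w$ stays in $\cU(\alpha_1,L_1)$, with $\alpha_1$ small and $L_1$ large, the implicit function theorem gives $C^1$ functions $y_j(t)$ such that
\[
\e\triangleq w-\sum_jQ_j(\cdot-y_j),\qquad \langle\e,Q_j'(\cdot-y_j)\rangle=0.
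\]
Put $d=y_2-y_1$. Using \eqref{ell} and differentiating the orthogonality conditions, we get
\begin{equation}\label{mod}
\Big\Vert Z-\sum_jZ_{c_j}(\cdot-y_j)\Big\Vert+\sum_j|\dot y_j-c_j|\leq C\big(\Vert\e\Vert+e^{-\delta d}\big).
\end{equation}
In particular $\dot d\geq(c_2-c_1)/2$. For a large constant $K$, define
\[
y_*=\tfrac12(y_1+y_2),\qquad \chi_1^2=\big(1+e^{(y-y_*)/K}\big)^{-1},\qquad \psi=\chi_2^2=1-\chi_1^2,
\]
\[
P_j=\int\chi_j^2\,\mathfrak p,\qquad E_j=\int\chi_j^2\,G,\qquad I=\int\psi_y(w^2+w_y^2).
\]
Below, $C$ and $\gamma$ are independent of $K$, while the terms $O(e^{-\delta d})$ may depend on it. We fix $K$ first, and then $\alpha_1$ and $L_1$.

\medskip
\noindent{\it Step 1. Monotonicity.} For $\beta\in\{0,1/c_1\}$, \eqref{laws} gives
\begin{equation}\label{flux}
\frac d{dt}(P_1-\beta E_1)=\int\psi_y\Big[\dot y_*(\mathfrak p-\beta G)+u(s-1)+G-\frac\beta2(p^2-u^2)\Big].
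\end{equation}
Let $\tilde Z=\sqrt{\psi_y}\,Z$. On $|y-y_*|\leq d/4$ we have $|w|\leq C\Vert\e\Vert+O(e^{-\delta d})$, and elsewhere $\psi_y$ is exponentially small. Also $|\partial_y\sqrt{\psi_y}|\leq K^{-1}\sqrt{\psi_y}$. Thus $\tilde p_y=\tilde u+b\tilde w$ and $\tilde u_y=\tilde p$ hold up to errors of $L^2$ norm
\[
C(K^{-1}+\Vert\e\Vert)\Vert\tilde Z\Vert_{L^2}+O(e^{-\delta d}).
\]
Up to errors of the same size, $\tilde u=-b(1-\partial_y^2)^{-1}\tilde w$ and $\tilde p=-b\partial_y(1-\partial_y^2)^{-1}\tilde w$.

Put $v=(c_1+c_2)/2$. Up to $C(K^{-1}+\Vert\e\Vert)I+O(e^{-\delta d})$, the right side of \eqref{flux} is then the quadratic form of $\tilde w$ with Fourier symbol
\[
\frac12(1+\omega^2-\beta b)\Big(v-b\frac{1-\omega^2}{(1+\omega^2)^2}\Big)\geq\frac12k^2(v-b)(1+\omega^2).
\]
We conclude that
\begin{equation}\label{monot}
\gamma I+O(e^{-\delta d})\leq\frac d{dt}(P_1-\beta E_1)\leq CI+O(e^{-\delta d}),\qquad\beta\in\{0,1/c_1\}.
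\end{equation}

\noindent{\it Step 2. Coercivity.} Let $\Delta_j=P_j-E_j/c_j-\cF_{c_j}(Q_j)$ and $\Pi_j=P_j-P(Q_j)$. We have $|\chi_j\partial_y^2\chi_j|\leq K^{-2}\chi_1^2\chi_2^2$. Hence $P_j$ and $E_j$ differ from $P(\chi_jw)$ and $E(\chi_jw)$ by at most
\[
C\int\chi_1^2\chi_2^2(K^{-2}+|w|)w^2\leq C(K^{-2}+\Vert\e\Vert)\Vert\e\Vert^2+O(e^{-\delta d}).
\]
Moreover, $\chi_jw=Q_j(\cdot-y_j)+\chi_j\e+O(e^{-\delta d})$ in $H^1$. By Taylor's formula and \eqref{coer},
\begin{equation}\label{loc}
\gamma\Vert\chi_j\e\Vert^2\leq\Delta_j+C\Pi_j^2+C(K^{-2}+\Vert\e\Vert)\Vert\e\Vert^2+O(e^{-\delta d}).
\end{equation}
Note also that $\Vert\chi_1\e\Vert^2+\Vert\chi_2\e\Vert^2\geq\Vert\e\Vert^2$.

\medskip
\noindent{\it Step 3. Stability.} Let $J(t)=\int_{t_0}^tI$. The sum $c_1\Delta_1+c_2\Delta_2+(c_2-c_1)P_1$ is conserved. So \eqref{monot} gives
\[
c_1\Delta_1+c_2\Delta_2\leq C\alpha^2-\gamma J+O(e^{-\delta L}),\qquad |\Pi_j|\leq C(\alpha+J)+O(e^{-\delta L}).
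\]
By \eqref{loc}, $\Vert\e\Vert^2+J\leq C(\alpha^2+J^2)+O(e^{-\delta L})$. A continuity argument proves the first assertion.

\medskip
\noindent{\it Step 4. Exponential convergence.} Under \eqref{out}, Step 3 shows that $\e$, $\Delta_j$ and $\Pi_j$ tend to zero, while $d$ grows linearly. Now let $J(t)=\int_t^\infty I$, which is finite by \eqref{monot}. Integrating \eqref{monot} from $t$ to $\infty$ gives
\[
\Delta_1\leq-\gamma J+O(e^{-\delta t}),\qquad |\Delta_2|+|\Pi_1|+|\Pi_2|\leq CJ+O(e^{-\delta t}).
\]
Add \eqref{loc} for $j=1$ to a small multiple, independent of $K$, of \eqref{loc} for $j=2$. This yields $\Vert\e\Vert^2+J\leq CJ^2+O(e^{-\delta t})$. Since $J\to0$, the remainder $\e$ decays exponentially, and \eqref{mod} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lin}]
Consider first one wave $Q$, in its moving frame. As in \eqref{ell}, the last two linearized equations can be solved in $H^1$. The equation $(\cD-A(Z_j))\zeta=F$ becomes
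\[
f_t=\mathcal Af+KF,\qquad f=\zeta^1.
\]
Here $K$ and $\mathcal A-c_j\partial_z$ are bounded on $H^1$, and $\mathcal AQ'=0$.

Differentiating the conservation laws with respect to the initial datum, we see that $e^{t\mathcal A}$ preserves $\langle P'(Q),f\rangle$ and $\langle\cL f,f\rangle$. Write $e^{t\mathcal A}f_0=\beta(t)Q'+f^\perp$ with $\langle f^\perp,Q'\rangle=0$. Then \eqref{coer} gives $\Vert f^\perp\Vert\leq C\Vert f_0\Vert$. Also $|\dot\beta|\leq C|\langle\mathcal Af^\perp,Q'\rangle|\leq C\Vert f_0\Vert$. Hence $\Vert e^{t\mathcal A}\Vert\leq C(1+|t|)$, and Duhamel's formula from $-\infty$ defines the inverse $S_j$ on $\cC_\sigma$.

For two waves, choose smooth functions $\chi_j$ of $y/t$ with $\chi_1^2+\chi_2^2=1$ and $\chi_j=1$ for $|y-c_jt|\leq\ell/4$. As multipliers on $H^1$, the commutators $[\cD,\chi_j]$ and the matrices $\chi_j(\tilde A-A(Z_j))$ tend to zero as $t\to-\infty$. Thus $S=\sum_j\chi_jS_j\chi_j$ satisfies
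\[
(\cD-\tilde A)S=1+o(1),\qquad S(\cD-\tilde A)=1+o(1)
\]
on $\cC_\sigma$ as $T\to-\infty$. A Neumann series gives the inverse. The last assertion follows from existence in $\cC_\sigma$ and uniqueness in $\cC_{\min\{\delta,\sigma\}}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{exp}]
Regard $X$ and $z$ as independent variables, and let
\[
\Psi\triangleq\cN\Big(Z_1+Z_2+\sum_{n=1}^NX^n\varphi_n\Big)-\cN(Z_1)-\cN(Z_2),\qquad Z_1=\cZ_{c_1}(Xe^{kz}).
\]
This vanishes at $X=0$. The coefficient of $X^n$ is $A(Z_2)\varphi_n+S_n$, where $S_n$ depends only on $\varphi_1,\dots,\varphi_{n-1}$. Each term of $S_n$ contains a factor $\varphi_i$ or a factor $O(|Z_2|)$. By induction, $S_n$ and $S_n'$ are $O(e^{(nk-\beta)z})$ at $+\infty$ and decay exponentially at $-\infty$.

Using Lemma \ref{lin}, we solve
\[
\big(\cD-A(Z_2)\big)(X^n\varphi_n)=X^nS_n
\]
in $\cC_{n\lambda_1}$. The solution has this product form by uniqueness and invariance under time translation in the moving frame.

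The equation for $\varphi_n\in H^1$ is an ordinary differential system. Its coefficients converge exponentially to a matrix whose eigenvalues are the roots of \eqref{cubic} with $\sigma=n\lambda_1$. This matrix is hyperbolic, and its only stable eigenvalue is less than $-\mu$. So $\varphi_n$ has the stated decay. The assertion on $\Phi_n$ follows because $Z_1$ and $Z_2$ are exact solutions.

Let $W=Z_1+Z_2+\sum X^n\varphi_n$. The error $\cN(W)-\cD W$ is the remainder after the Taylor polynomial of degree $N$ of $\Psi$ in $X$. We bound it, together with its $z$-derivative, in three regions. Recall that $(N+1)k>\beta$.
\begin{itemize}
\item For $z\leq0$, it is $O(X^{N+1}e^{\delta z})$.
\item For $0\leq z\leq\ell$, the sum $Z_2+\sum X^n\varphi_n$ is a polynomial in $Xe^{kz}\in[0,1]$ with coefficients $O(e^{-\beta z})$. Taylor's formula in this variable gives the bound $Ce^{-\beta z}(Xe^{kz})^{N+1}\leq Ce^{-\beta\ell}$.
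\item For $z\geq\ell$, both $\Psi$ and its Taylor polynomial are bounded by
\[
C\sum_{n=0}^NX^ne^{(nk-\beta)z}\leq Ce^{-\beta\ell}e^{-(\beta-Nk)(z-\ell)}.
\]
\end{itemize}
The $H^1$ norm of the error is therefore $O(\ell^{1/2}e^{-\beta\ell})$. The factor $\ell^{1/2}$ can be dropped, since $\beta<\mu$ is arbitrary.

Finally, $Z-W\in\cC_\delta$ and $(\cD-\tilde A)(Z-W)=\cN(W)-\cD W$, where $\tilde A$ is the mean of $A$ between $W$ and $Z$. Lemma \ref{lin} gives the estimate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tail}]
Lemma \ref{exp} implies that $\Vert Z-Z_1\Vert_{H^1(z>\ell)}\leq Ce^{-\beta\ell}$ for an incoming solution. By Lemma \ref{stab}, we may apply this to a translate of the reflection \eqref{PT} of $Z$. With $\zeta=Z-Z_1^+$, we obtain
\[
\Vert\zeta(t)\Vert_{H^1(y<c_1t+y_1^+)}\leq Ce^{-\beta(c_2-c_1)t}\qquad\text{as }t\to+\infty,
\]
for every $\beta<\mu$. Fix $\beta\in(\nu,\mu)$. We have $\cD\zeta=(A_0+B)\zeta$ with $|B|\leq C(|Z|+|Z_1^+|)$.

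Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For large $L$ and $t$, the matrix $B$ is as small as we wish on the support of $\chi(y-c_1t+L)$. We apply Proposition \ref{back} to $\chi(y-c_1t+L)\zeta$, with the speed $c_1$ and $t_1=+\infty$. The source is the commutator term, whose weighted norm is $O(e^{-\beta(c_2-c_1)t})$. The time integral converges because
\[
\nu\big(c(\nu)-c_1\big)<\beta(c_2-c_1).
\]
So $\Vert\zeta(t)\Vert_\nu<\infty$ for large $t$.

On a compact time interval, $B$ is small for $y\leq-L$ with $L$ large. A second application of Proposition \ref{back}, with the cutoff $\chi(y+L+1)$, extends the conclusion to all $t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{absent}]
Let $\lambda^*=\max_{[0,k']}\lambda\geq\lambda_1$. On $[0,\min\{k,k'\}]$ we have $\lambda\leq\lambda_1$, and for $\nu\geq k$ we have $\lambda(\nu)\leq\nu(c_2-c_1)$. Hence $\lambda^*<\mu(c_2-c_1)$, and $n_*\triangleq\lfloor\lambda^*/\lambda_1\rfloor$ satisfies $1\leq n_*\leq N$. Choose $\sigma$ and $\bar\nu\in(k',\mu)$ such that
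\[
\max_{[0,\bar\nu]}\lambda<\sigma<\min\{(n_*+1)\lambda_1,\ \mu(c_2-c_1)\}.
\]
Since $Z_1^+=\cZ_{c_1}(\theta Xe^{kz})$, we define
\[
g_0=Z_c,\quad g_n=\Phi_n-\theta^n\ba_ne^{nkz},\quad g=\sum_{n=0}^{n_*}X^ng_n,\quad \rho=Z-Z_1^+-g.
\]
Lemma \ref{exp} gives $\Vert\rho\Vert_{H^1(z<1)}\leq Ce^{\sigma t}$ as $t\to-\infty$. Let
\[
\nu_0\triangleq\sup\{\nu\leq\bar\nu:\ g_n=O(e^{\nu z})\text{ at }-\infty\text{ for all }n\leq n_*\}>0.
\]
It suffices to show that $\nu_0=\bar\nu$. Suppose that $\nu_0<\bar\nu$. In what follows, $\delta>0$ is small and $z\leq1$.

\medskip
\noindent{\it Step 1. The Laplace transform has a pole at $\nu_0$.} Let
\[
\Psi=\cN(Z_1^++g)-\cN(Z_1^+)-A_0g.
\]
This function and its $X$-derivatives are bounded by $C\big(\sum|g_n|\big)\big(e^{kz}+\sum|g_n|\big)$, and so they are $O(e^{(\nu_0+3\delta)z})$. By Lemma \ref{exp}, $(\cD-A_0)g$ is the Taylor polynomial of degree $n_*$ of $\Psi$ in $X$.

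Thus each $g_n$ solves a system with constant coefficients and a source $O(e^{(\nu_0+3\delta)z})$. For $1\leq n\leq n_*$ we have $n\lambda_1\leq\lambda^*$, so the characteristic roots are real and at most double. Consequently
\[
g_n^1=(\alpha_n+\beta_nz)e^{\nu_0z}+O(e^{(\nu_0+2\delta)z}),
\]
where $\alpha_n=\beta_n=0$ unless $n\lambda_1=\lambda(\nu_0)$. A homogeneous solution is determined by its first component. By the definition of $\nu_0$, exactly one pair $(\alpha_n,\beta_n)$ is therefore nonzero.

Let $V=\chi(z)\rho$, with $\chi$ as in the preceding proof, and put
\[
\widehat V(t,\nu)\triangleq\int e^{-\nu z}V^1(t,z)\,dz,\qquad 0<\mathrm{Re}\,\nu<\nu_0.
\]
By Lemma \ref{tail}, the contribution of $Z-Z_1^+$ is holomorphic for $0<\mathrm{Re}\,\nu<\mu$. Hence, for each large negative $t$, the function $\widehat V(t,\cdot)$ has a pole at $\nu_0$.

\medskip
\noindent{\it Step 2. Weighted bounds.} We have
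\[
\cD\rho=\cN(Z_1^++g+\rho)-\cN(Z_1^++g)+O\big(X^{n_*+1}e^{(\nu_0+3\delta)z}\big).
\]
Write the difference as $(A(Z_2)+B)\rho$, where $|B|\leq C(Xe^{2\delta z}+|\rho|)$, and set $B=0$ for $z>1$. Then
\begin{equation}\label{eqV}
\cD V=(A_0+B)V+F,\qquad \Vert F(t)\Vert_\nu\leq Ce^{\sigma t}\quad\text{for }0\leq\nu\leq\nu_0+2\delta.
\end{equation}
Here $F$ collects the Taylor remainder, the commutator with $\chi$, and $(A(Z_2)-A_0)V$. The last term is bounded using $\Vert V\Vert_0\leq Ce^{\sigma t}$ and $A(Z_2)-A_0=O(e^{\mu z})$.

Choose $T$ so negative that $\sup|B|$ is small for $t\leq T$. By Lemma \ref{tail}, $\Vert V(T)\Vert_\nu<\infty$ for $\nu<\nu_0$. Since $\sigma>\lambda(\nu)$, Proposition \ref{back} gives
\begin{equation}\label{Vb}
\Vert V(t)\Vert_\nu\leq Ce^{(\lambda(\nu)-\lambda_1/4)t},\qquad t\leq T,
\end{equation}
locally uniformly in $\nu\in[0,\nu_0)$. We interpolate between \eqref{Vb} at $\nu_0/2$ and $\Vert V\Vert_0\leq Ce^{\sigma t}$. As $\sigma>\lambda_1$, for small $\delta$ this yields
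\begin{equation}\label{small}
\Vert V(t)\Vert_\delta+\Vert B(t)\Vert_\delta\leq Ce^{\lambda_1t}.
\end{equation}

For $0\leq\nu\leq\nu_0+\delta/2$, the Cauchy-Schwarz inequality gives
\[
\int e^{-\nu z}|BV|\,dz\leq C\Vert B\Vert_\delta\Vert V\Vert_{\max\{\nu-\delta,0\}}.
\]
We combine this with \eqref{eqV}--\eqref{small} and the continuity of $\lambda$. For $\delta$ small and some $\gamma>0$,
\begin{equation}\label{src}
\int e^{-\nu z}|BV+F|\,dz\leq Ce^{(\lambda(\nu)+\gamma)t},\qquad 0\leq\nu\leq\nu_0+\delta/2.
\end{equation}

\noindent{\it Step 3. The Laplace transform is regular at $\nu_0$.} Take the transform of \eqref{eqV} and eliminate the last two components. This gives
\[
\partial_t\widehat V=\lambda(\nu)\widehat V+h(t,\nu).
\]
Here $h$ is a linear combination of the transforms of the components of $BV+F$, with coefficients that are rational in $\nu$ and have poles only at $\pm1$.

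For small $\nu>0$ we have $\lambda(\nu)<\lambda_1$. By \eqref{small}, $e^{-\lambda(\nu)t}\widehat V(t,\nu)\to0$ as $t\to-\infty$. For such $\nu$,
\[
\widehat V(T,\nu)=\int_{-\infty}^Te^{\lambda(\nu)(T-t)}h(t,\nu)\,dt.
\]
By \eqref{src}, the right side is holomorphic in a complex neighborhood of the interval $(0,\nu_0]$. The identity therefore extends to $(0,\nu_0)$, and $\widehat V(T,\nu)$ stays bounded as $\nu\uparrow\nu_0$. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coef}]
In the recursion for \eqref{frob}, the determinant at order $n$ is a nonzero multiple of the cubic \eqref{cubic} evaluated at $\nu+n\mu$. For $\nu\in[0,\mu]$ it vanishes only when $\nu=0$ and $n=1$.

To examine this case, note that $U=\mu^2+(3+(a-1)\xi)Q+O(Q^2)$. With $\mathbf y_1=\varrho(\varphi,h)$, the equations at order one are
\[
(\nu+\mu)h=\varphi+\nu,\qquad \big(\mu^2-(\nu+\mu)^2+\Lambda(\nu+\mu)\big)\varphi+\big(3+(a-1)\xi\big)\nu=\Lambda(1+h),
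\]
where $\Lambda=\nu(\mu^2-\nu^2)/(1-\nu^2)$. After division of the second equation by $\nu$, this system is regular at $\nu=0$. Its solution there is $\varphi=\mu h_0$, $h=h_0$, where
\begin{equation}\label{h0}
h_0=\frac{2+a\xi}{\mu^2(3-\mu^2)},\qquad 1-h_0=-\frac{\xi^2(c+1)}{\mu^2(3-\mu^2)}.
\end{equation}
So $Y_\nu$ is holomorphic in $\nu$ near $[0,\mu]$, and $\cR$ is analytic on $[0,\mu]$.

At $\Lambda=0$, the solutions of $\cL f=0$ that decay at $-\infty$ are the multiples of $Q'$. Therefore
\[
Y_0=\big(h_0Q',\,1+h_0(s-1)\big),\qquad \varrho Y_\mu=(Q',\,s-1).
\]
Near $k=0$ we use $\Lambda$ as the parameter and expand $\varrho Y_{k'}=\sum_j\Lambda^j(f_j,H_j)$. By \eqref{frob}, each $(f_j,H_j)$ decays exponentially at $-\infty$, and the Taylor coefficients of $Y_k$ grow at most polynomially there.

By \eqref{ode}, \eqref{prof} and \eqref{dc},
\[
\cL f_1=s(s-1)-Q''=\frac{s-r}c=-c\,\cL\,\partial_cQ.
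\]
Thus $f_1=-c\,\partial_cQ+\beta Q'$ for a constant $\beta$, and $f_1$ also decays exponentially at $+\infty$. By \eqref{rel},
\[
H_1(+\infty)=-c\,\partial_c\int(s-1)\,dz=c\,(\partial_cM+\partial_cP).
\]
Next, $\cL f_2=sH_1-f_1'$. The Wronskian $W=f_2Q''-f_2'Q'$ vanishes at $-\infty$ and satisfies $W'=Q'\cL f_2$. Integration by parts gives
\[
W(+\infty)=\int\big(Q''-s(s-1)\big)f_1\,dz=\int(s-r)\,\partial_cQ\,dz=\partial_cE=c\,\partial_cP.
\]

We now expand $\{\varrho Y_{k'},Y_k\}$ in $\Lambda$ and evaluate each coefficient in the limit $z\to+\infty$. Up to order two, every term containing $f_0$, $H_0$, $f_1$ or their derivatives tends to zero. The coefficients of $1$ and $\Lambda$ vanish, and that of $\Lambda^2$ equals
\[
H_1(+\infty)-h_0W(+\infty)=c\,\big(\partial_cM+(1-h_0)\,\partial_cP\big).
\]
Differentiating the second identity in \eqref{rel} gives $b(c+1)\,\partial_cP=(c-b)\,\partial_cM+M$. We also have $c-b=b\mu^2/\xi$ and $2\mu\,\partial_c\mu=\xi^2/b$. With \eqref{h0}, the coefficient becomes
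\[
\frac{c}{3-\mu^2}\Big(2\,\partial_cM-\frac{\xi^2M}{b\mu^2}\Big)=\frac{2c\mu}{3-\mu^2}\,\partial_c\Big(\frac M\mu\Big).\qedhere
\]
\end{proof}

\end{document}
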